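# Para-exceptional lattices beyond affine type, and the $K(\pi,1)$ problem for simple elliptic singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hanson and Reading showed that the para-exceptional sequences of a tame hereditary algebra define a Garside structure, the McCammond–Sulway lattice. We extend this theorem to every connected tame hereditary category with a tilting object, over any field. The new case is the tubular one, where the Weyl group is elliptic. We deduce that dual elliptic Artin groups embed in Garside groups and have aspherical interval complexes. We then prove that the discriminant complements of the simple elliptic singularities $\widetilde E_6,\widetilde E_7,\widetilde E_8$ are aspherical.

## 1. Introduction

Let $k$ be a field and let $\mathcal H$ be one of the following categories.

- **Affine case:** $\operatorname{mod}\Lambda$, for a connected tame hereditary algebra $\Lambda$.
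- **Tubular case:** $\operatorname{coh}\mathbb X$, for a tubular exceptional curve $\mathbb X$. For algebraically closed $k$, these curves are the weighted projective lines of types $(2,2,2,2)$, $(3,3,3)$, $(2,4,4)$ and $(2,3,6)$.

Up to derived equivalence, these are all the connected tame hereditary categories with a tilting object [HaRe]. Put $D=D^b(\mathcal H)$ and $n=\operatorname{rank}K_0(D)$. Let $\mathcal E$ be the poset of *exceptional subcategories*, the thick subcategories generated by exceptional sequences.

The poset $\mathcal E$ is the noncrossing partition poset of an affine Weyl group [HK], or of the hyperbolic extension of an elliptic Weyl group of codimension one [BBNS]. It has an interval complex $K(\mathcal E)$, whose fundamental group $G(\mathcal E)$ is the *dual Artin group* (see §3).

### Previous results

In the affine case, McCammond and Sulway [McS] enlarged $\mathcal E$ to a Garside lattice and embedded $G(\mathcal E)$ in its Garside group. Hanson and Reading [HR, Theorems 8.12, 11.9, 12.1] constructed this lattice from para-exceptional sequences and proved its Garside property by representation theory. Paolini and Salvetti [PS] proved that $K(\mathcal E)$ is aspherical and deduced the affine $K(\pi,1)$ conjecture. I know of no Garside completion or asphericity theorem for $\mathcal E$ in the tubular case.

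For simple elliptic singularities, Looijenga [Lo] described the discriminant complement and van der Lek [vdL] presented its fundamental group. Allcock [Al, Theorem 8.1] proved asphericity assuming a CAT(0) conjecture. Saito [Sa2] has proposed a construction of second homotopy classes aimed at these spaces. The announced proof of the $K(\pi,1)$ conjecture for all Artin groups [OA] concerns Coxeter systems, and its statement does not include these spaces.

### New results

The non-exceptional indecomposables of $\mathcal H$ lie in families of tubes $\mathcal R_q$, indexed by *slopes*. There is one slope in the affine case, and $q\in\mathbb Q\cup\{\infty\}$ in the tubular case. Call $q$ *split* if $\mathcal R_q$ has at least two non-homogeneous tubes. For tubular weighted projective lines, every slope is split.

Let $\mathcal B$ consist of the exceptional objects and all bricks in the non-homogeneous tubes of split slopes. A *para-exceptional sequence* is a sequence $(X_1,\dots,X_s)$ in $\mathcal B$ with $\operatorname{Hom}^*(X_j,X_i)=0$ for $i<j$. Define
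$$\mathcal L=\{\mathcal B\cap S^\perp : S\subseteq\mathcal B\},$$
ordered by inclusion. We use the terms *binary chain system* and *combinatorial Garside structure* as in [HR, §3]. In particular, infinitely many atoms are allowed.

**Theorem A.** *In both cases, over any field, the maximal para-exceptional sequences form a binary chain system with labelled poset $\mathcal L$, and $\mathcal L$ is a combinatorial Garside structure containing $\mathcal E$. The poset $\mathcal E$ is a lattice if and only if no slope is split, and then $\mathcal E=\mathcal L$.*

**Theorem B.** *The group $G(\mathcal E)$ embeds in the Garside group $G(\mathcal L)$. The complex $K(\mathcal E)$ is aspherical, so $G(\mathcal E)$ is torsion-free. For tubular weighted projective lines, $G(\mathcal E)$ has solvable word problem.*

**Theorem C.** *The discriminant complements of $\widetilde E_6,\widetilde E_7,\widetilde E_8$ are homotopy equivalent to $K(\mathcal E)$ for the complex weighted projective lines of types $(3,3,3)$, $(2,4,4)$, $(2,3,6)$, respectively. In particular, they are aspherical.*

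**Corollary D.** *In types $E_6,E_7,E_8$, the elliptic (double affine) Artin groups are torsion-free and have solvable word problem. The complements of the elliptic Weyl arrangements of these types are aspherical.*

The affine case of Theorem A is the Garside theorem of Hanson and Reading. The tubular cases of Theorems A and B are new, as are Theorem C and Corollary D. Nothing is claimed in wild type.

The key to Theorem A is a non-symmetric orthomodular law; the link between orthomodularity and Garside theory goes back to Rump [Ru]. Section 3 adapts the amalgam arguments of [McS, PS]. Section 4 uses complexes of rigid objects, as do [JN] and, in affine type, [YZ]. The covering by rays in §5 follows Bessis [Be2].

## 2. The lattice

### 2.1 Standard facts

We take indecomposables of $D$ up to shift, so that they lie in $\mathcal H$. Write $\chi$ for the Euler form and $\langle S\rangle$ for thick closure. Perpendicular categories are taken with respect to $\operatorname{Hom}^*$. Serre duality gives $S^\perp={}^\perp(\tau S)$.

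Thick subcategories are closed under kernels and cokernels of maps in $\mathcal H$. If $E$ is a set of Hom-orthogonal bricks, then $\langle E\rangle\cap\mathcal H$ consists of the objects filtered by $E$. In particular, a brick $X$ is the only brick in $\langle X\rangle$.

For thick $U,V$ with $\operatorname{Hom}^*(V,U)=0$, write $UV=\langle U,V\rangle$. Then $U=UV\cap V^\perp$ and $V=UV\cap{}^\perp U$. A thick $W$ with $V\subseteq W\subseteq UV$ equals $(W\cap U)V$, and symmetrically.

We use the following facts. See [CB, Ri, KM] for (F1), and [DR, LM, Ku] for (F2) and (F3).

**(F1)** If $U$ is exceptional and $W\supseteq U$ is thick, then
$$W=(W\cap U^\perp)\,U=U\,(W\cap{}^\perp U).\tag{1}$$
If $W$ is also exceptional, so are both complements. An exceptional sequence generates $D$ if and only if it has length $n$.

**(F2)** The tubes of $\mathcal R_q$ are pairwise orthogonal. Its non-homogeneous tubes $T_1,\dots,T_m$, where $m=m_q$, have ranks $p_i$ with $\sum(p_i-1)=n-2$. There is a class $\delta_q\ne0$ with $\chi(\delta_q,-)=-\chi(-,\delta_q)$ such that:

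- the simples of each tube of $\mathcal R_q$ sum to a nonzero rational multiple of $\delta_q$;
- an indecomposable $X$ lies in $\mathcal R_q$ if and only if $\chi(\delta_q,X)=0$.

**(F3)** A tube of rank $p$ is uniserial. An indecomposable in it is exceptional if and only if it has length less than $p$, and is a brick if and only if it has length at most $p$. Call the bricks of length $p$ *long*. For a long brick $F$, an object of the tube lies in $F^\perp$ if and only if the top of $F$ is not among its composition factors.

**Lemma 2.1.**

1. *Every non-exceptional thick subcategory contains a long brick.*
2. *If $F$ is a long brick of slope $q$, then $F^\perp$ and ${}^\perp F$ lie in $\langle\mathcal R_q\rangle$.*
3. *An exceptional subcategory contained in $\langle\mathcal R_q\rangle$ has only exceptional indecomposables.*
4. *For a tube $T$, equation (1) holds for all thick $U\subseteq W\subseteq\langle T\rangle$. Put $\omega(U)=0$ if $U$ is exceptional and $\omega(U)=1$ otherwise. Then $\omega(UV)=\omega(U)+\omega(V)$ inside $\langle T\rangle$.*

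*Proof.* An indecomposable of length greater than $p$ in a tube of rank $p$ has an endomorphism with cokernel of length $p$. So a thick subcategory without long bricks has only exceptional indecomposables. By (F1), it is generated by any maximal exceptional sequence in it. This proves part 1.

Part 2 follows from (F2).

For part 3, the Euler form is nondegenerate on the span of an exceptional sequence. The class of a long brick of slope $q$ is nonzero and orthogonal to all of $\langle\mathcal R_q\rangle$. Hence the subcategory contains no long brick.

For part 4, we may assume by (F1) that $U$ contains a long brick $F$. The category $A=F^\perp\cap\langle T\rangle$ is generated by all simples but one. Thus $\langle T\rangle=A\langle F\rangle$, and every thick subcategory of $A$ is exceptional. Now
$$U=(U\cap A)\langle F\rangle,\qquad W=(W\cap A)\langle F\rangle.$$
By (F1), $W\cap A=V(U\cap A)$ for some $V$, so $W=VU$. The other equality is symmetric, using ${}^\perp F=(\tau^{-1}F)^\perp$. Finally, if one factor of a product contains a long brick, then the other factor is exceptional. This gives additivity. ∎

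### 2.2 Closed sets

For $S\subseteq\mathcal B$, put $r(S)=\mathcal B\cap S^\perp$ and $l(S)=\mathcal B\cap{}^\perp S$. Since $\tau$ permutes $\mathcal B$, the sets of the form $r(S)$ are exactly those of the form $l(S)$. Call them *closed*.

The closed sets form the complete lattice $\mathcal L$, with intersection as meet. The maps $r$ and $l$ are mutually inverse anti-automorphisms of $\mathcal L$. The closure $lr(S)$ of $S$ depends only on $\langle S\rangle$.

For thick $U$, put $|U|=\mathcal B\cap U$. Every closed set $A$ equals $|\langle A\rangle|$. If $U$ is exceptional, then $r(|U|)=|U^\perp|$ and $l(|U^\perp|)=|U|$. Thus $U\mapsto|U|$ identifies $\mathcal E$ with a subposet of $\mathcal L$ stable under $r$ and $l$.

For split $q$, let $\mathcal F_q$ be the lattice of thick subcategories $U=\bigoplus U_i$ of
$$\mathcal N_q=\langle T_1\rangle\oplus\dots\oplus\langle T_m\rangle.$$
Each such $U$ is generated by $|U|$, since the simple objects of $U\cap\mathcal H$ are bricks. Put $\omega(U)=(\omega(U_i))_i\in\{0,1\}^m$, and call $U$ *mixed* if this vector is not constant. Let $\iota(U)$ be the closure of $|U|$.

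**Lemma 2.2.** *The map $\iota:\mathcal F_q\to\mathcal L$ is injective, and $\iota(\mathcal N_q)=\mathcal B$. If $U$ is not mixed, then $\iota(U)\in\mathcal E$. If $U$ is mixed, then $\iota(U)=|U|\notin\mathcal E$. Every element of $\mathcal L\setminus\mathcal E$ arises in this way, for a unique split slope.*

*Proof.* Put $V=U^\perp\cap\mathcal N_q$. Then $\mathcal N_q=VU$ and $\omega(U)+\omega(V)=(1,\dots,1)$.

If $\omega(U)=0$, then $U$ is exceptional. Otherwise $r(|U|)=|V|$ by Lemma 2.1(2), so $\iota(U)=|{}^\perp V|$. If $\omega(V)=0$, this lies in $\mathcal E$. If $\omega(V)\neq0$, it equals $|U|$ by Lemma 2.1(2), and it is not in $\mathcal E$ by Lemma 2.1(3). In every case $\iota(U)\cap\mathcal N_q=|U|$, which gives injectivity. Taking $V=0$ gives $\iota(\mathcal N_q)=\mathcal B$.

Now let $A\in\mathcal L\setminus\mathcal E$. Neither $\langle A\rangle$ nor $\langle r(A)\rangle$ is exceptional, so they contain long bricks $F$ and $F'$, respectively. By Lemma 2.1(2), these have the same slope $q$, and $A$ and $r(A)$ lie in $\mathcal R_q$. Hence $A$, $r(A)$, $F$ and $F'$ lie in its non-homogeneous tubes. By (F3), $F$ and $F'$ lie in different tubes, and the component of $\langle A\rangle$ in the tube of $F'$ is exceptional. So $q$ is split and $\langle A\rangle$ is mixed. ∎

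**Proposition 2.3 (orthomodular law).** *If $A\subsetneq C$ are closed, then $C\cap r(A)$ and $C\cap l(A)$ are nonempty.*

*Proof.* If $A,C\in\mathcal E$, use (F1).

If $C\notin\mathcal E$, then $\langle A\rangle\subsetneq\langle C\rangle\subseteq\mathcal N_q$ for a split $q$. By Lemma 2.1(4), both complements are nonzero, so they contain elements of $\mathcal B$.

If $A\notin\mathcal E$, apply the preceding case to $r(C)\subsetneq r(A)$ and to $l(C)\subsetneq l(A)$. ∎

### 2.3 Proof of Theorem A

For closed $A,B$ with $B\subseteq l(A)$, define $AB=A\vee B$. This partial product is associative, because $l(A\vee B)=l(A)\cap l(B)$. It extends the product on $\mathcal E$.

Let $A\subseteq C$ be closed, and put $B_0=C\cap l(A)$. If $AB_0\neq C$, Proposition 2.3 gives an element of $B_0\cap l(B_0)$, which is impossible. Conversely, suppose $AB=C$. Then $B\subseteq B_0$, and a strict inclusion would give an element of $B_0\cap l(B)\subseteq C\cap l(C)$. Together with the symmetric argument, this proves
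$$AB=C\iff B=C\cap l(A),\qquad BA=C\iff B=C\cap r(A).\tag{2}$$
In particular, $B\mapsto AB$ is an isomorphism $[\varnothing,C\cap l(A)]\to[A,C]$.

For $X\in\mathcal B$, the category $\langle X\rangle$ is exceptional or mixed, so $\{X\}$ is closed. Hence $C$ covers $A$ exactly when $C\cap l(A)$ is a singleton. Label the cover by its element.

By (2), the label sequences of saturated chains from $A$ to $C$ are exactly the para-exceptional sequences with closure $C\cap l(A)$. A para-exceptional sequence is maximal exactly when its closure is $\mathcal B$. Indeed, otherwise a term can be appended, while if the closure is $\mathcal B$, then (2) rules out any insertion.

A para-exceptional sequence is either exceptional, or lies in some $\mathcal N_q$ with at most one long brick in each tube. So $\mathcal L$ has finite height.

A maximal non-exceptional sequence generates $\mathcal N_q$, since $\iota$ is injective. By additivity of $\omega$ and of $K_0$, it has $p_i$ terms in $T_i$, exactly one of which is long. It therefore has $n-2$ exceptional terms and $m_q$ long terms. Give exceptional objects weight $1$, and long bricks of slope $q$ weight $2/m_q$. Only finitely many weights occur, and every maximal chain has weight $n$.

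An element of $\mathcal L$ is determined by the labels of a chain from the bottom to it, or from it to the top. So the maximal sequences form a binary chain system with poset $\mathcal L$ [HR, Proposition 3.8]. By (2), every para-exceptional sequence is both a prefix and a postfix, so $\mathcal L$ is balanced. Two intervals sharing one label sequence share all of them, so $\mathcal L$ is group-like [HR, Proposition 3.11]. Thus $\mathcal L$ is a combinatorial Garside structure.

If no slope is split, then $\mathcal L=\mathcal E$ by Lemma 2.2. If $q$ is split, then $|\langle T_1\rangle|\notin\mathcal E$ is the join in $\mathcal L$ of the simples of $T_1$. It is also the meet of the sets $r(\{S\})\in\mathcal E$, for $S$ simple in $T_2,\dots,T_m$. Hence the simples of $T_1$ have no join in $\mathcal E$. ∎

## 3. Proof of Theorem B

A *germ* is a set $P$ with an associative, cancellative partial product, a unit $1$, and an additive integer length that is positive away from $1$. It is *balanced* if left and right divisibility agree and have a greatest element $\Delta$. We then define $\partial x$ by $x\,\partial x=\Delta$.

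The nerve $N(P)$ is the simplicial set of tuples whose product is defined. Let $K(P)$ be its realization and $G(P)=\pi_1K(P)$.

We use the following results of Garside theory [Be1; DDGKM; PS, §2]. If a balanced germ is a lattice, then $K(P)$ is aspherical. Moreover, each element of $G(P)$ has a unique normal form $\Delta^jx_1\cdots x_s$, with $x_i\ne1,\Delta$ and $\partial x_i\wedge x_{i+1}=1$.

By §2, these results apply to $\mathcal L$, to the germ $P_i$ of thick subcategories of $\langle T_i\rangle$, and to $\mathcal F_q=\prod P_i$.

**Lemma 3.1.** *Let $P$ be a balanced germ, and let $\omega:P\to\{0,1\}$ be additive with $\omega(\Delta)=1$. Put $P^0=\omega^{-1}(0)$. The inclusion of $K(P^0)$ in the infinite cyclic cover of $K(P)$ defined by $\omega$ is a homotopy equivalence.*

*Proof.* The nondegenerate simplices of the cover are $(j;x_1,\dots,x_s)$, where $j\in\mathbb Z$ is the level of the first vertex and all $x_i\ne1$. Those contained in level $j$ form a copy $K_j$ of $K(P^0)$. It suffices to show that the slab between levels $j$ and $j+1$ deformation retracts to each of its ends.

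The simplices of the slab outside $K_{j+1}$ are those starting at level $j$. Pair each one whose product $x$ differs from $\Delta$ with $(j;x_1,\dots,x_s,\partial x)$. This is a perfect matching. Order the pairs first by $s$, and then by the position of the unique entry with $\omega=1$ in the longer tuple.

Every face of the longer simplex, other than its partner, lies in $K_{j+1}$ or in an earlier pair. So the slab is built from $K_{j+1}$ by filling horns. The argument for $K_j$ is symmetric. ∎

**Embedding and asphericity.** Let $\mathcal D_q\subset\mathcal F_q$ be the balanced subgerm of non-mixed elements. The common value of the coordinates of $\omega$ is an additive function on it, with $\mathcal D_q^0=\prod P_i^0$.

By Lemma 3.1, each $K(P_i^0)$ is aspherical and $G(P_i^0)\to G(P_i)$ is injective. Applying the lemma to $\mathcal D_q$ shows that $K(\mathcal D_q)$ is aspherical. It also shows that $G(\mathcal D_q)\to G(\mathcal F_q)$ is injective, since an element of the kernel has $\omega=0$.

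The map $\iota$ preserves joins, products and $\Delta$. It therefore preserves $\partial$, and hence meets. So it preserves normal forms, and $G(\mathcal F_q)\to G(\mathcal L)$ is injective. Consequently $G(\mathcal D_q)\to G(\mathcal E)$ is injective too.

If a simplex of $K(\mathcal L)$ has an entry outside $\mathcal E$, that entry contains a long brick of some slope $q$. All entries then lie in $\mathcal N_q$, so the simplex comes from $K(\mathcal F_q)$. Thus $K(\mathcal L)$ is obtained from $K(\mathcal E)$ by attaching each $K(\mathcal F_q)$ along $K(\mathcal D_q)$.

This is a tree of spaces with $\pi_1$-injective edge maps, so $G(\mathcal E)$ embeds in $G(\mathcal L)$. In the contractible universal cover of $K(\mathcal L)$, the preimages of $K(\mathcal F_q)$ and $K(\mathcal D_q)$ have contractible components. By Mayer–Vietoris, the components of the preimage of $K(\mathcal E)$ are acyclic. They are universal covers of $K(\mathcal E)$, which is therefore aspherical. Since it is finite-dimensional, $G(\mathcal E)$ is torsion-free.

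**The word problem.** Let $\mathbb X$ be a tubular weighted projective line. The telescopic functors of [LM] carry $\mathcal R_\infty$ to $\mathcal R_q$ and act on $K_0$ by matrices computable from $q$. So we can list $\mathcal B$ by slope, tube, top and length, and compute all classes. Vanishing of $\operatorname{Hom}^*(X,Y)$ is decidable: within a slope, use the uniserial structure; for different slopes, it is equivalent to $\chi(X,Y)=0$.

Given a finite nonempty $S\subset\mathcal B$, we can find an element of $r(S)$ or decide that none exists.

- If $S$ has a single slope $q$, it suffices to search the finite set $|\mathcal N_q|$, by Lemmas 2.1(4) and 2.2.
- Otherwise $\{y:\chi(S,y)=0\}$ meets the radical of the semidefinite form $\chi(y,y)$ trivially. So it suffices to check its finitely many vectors with $\chi(y,y)=1$.

Repeatedly adjoin the element found to $S$. By Proposition 2.3, this process ends with a finite set of new elements whose closure is $r(S)$.

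Represent closed sets by finite generating subsets. Then $r$, $l$, joins and inclusion are computable. Hence so are meets, the quotients in (2), and normal forms in $G(\mathcal L)$. ∎

## 4. An acyclic double complex

From now on, $\mathbb X$ is a tubular weighted projective line over $\mathbb C$. Call $U\in\mathcal E$ *finite* if it has finitely many exceptional objects. Let $\ell(U)$ be the length of a generating exceptional sequence. Intervals of subcategories are taken in $\mathcal E$.

For a bounded poset $P$, let $C_b(P)$ be the free abelian group on chains $\hat0=x_0<\dots<x_b=\hat1$. The differential is the alternating sum of deletions of interior terms. For $0\ne W\in\mathcal E$ and $a,b\ge1$, put
$$\Gamma_{a,b}(W)=\bigoplus_{\substack{W=V_1\cdots V_a\\ 0\ne V_i\in\mathcal E}}C_b\bigl([0,V_1]\times\dots\times[0,V_a]\bigr).$$
This is a double complex. Its other differential is the alternating sum of the maps merging adjacent factors, induced by the poset embeddings
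$$[0,U]\times[0,V]\to[0,UV],\qquad(U',V')\mapsto U'V'.\tag{3}$$

**Proposition 4.1.** *If $W\ne D$ is not finite, then the total complex of $\Gamma(W)$ is acyclic.*

Choose an exceptional $X_0$ with $W\subseteq X_0^\perp$. After an autoequivalence, $X_0$ is a torsion sheaf [LM]. Then $\mathcal A=X_0^\perp\cap\mathcal H$ is the product of $\operatorname{coh}\mathbb X'$, for a domestic weighted projective line $\mathbb X'$, and a possibly zero module category of type $A$ [GL]. For the rest of this section, objects lie in $\mathcal A$ and subcategories lie in $X_0^\perp$.

We have $\operatorname{Hom}(\text{torsion},\text{bundle})=0=\operatorname{Ext}^1(\text{bundle},\text{torsion})$. The indecomposable bundles of $\mathcal A$ are exceptional, have bounded rank, and form a single directed Auslander–Reiten component. By Lemma 2.1(3), an exceptional subcategory without bundles has finitely many indecomposables. Its intersection with $\mathcal A$ is thus the module category of a union of Dynkin quivers.

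Let $\mathcal C$ be either the set of indecomposable bundles, or the set of indecomposables of an exceptional subcategory without bundles. In both cases $\mathcal C$ has a *directed order*: a total order with finite intervals such that $\operatorname{Hom}(X,Y)\ne0$ implies $X\le Y$. Taking a summand of the middle term of a nonsplit extension gives, for $X,Y\in\mathcal C$,
$$\operatorname{Ext}^1(X,Y)\ne0\ \Longrightarrow\ Y<Z<X\text{ for some }Z\in\mathcal C\cap\langle X,Y\rangle.\tag{4}$$

An *exceptional set* is a set that can be ordered into an exceptional sequence. A *rigid set* is a set of exceptional objects with no $\operatorname{Ext}^1$ between them. Rigid sets are exceptional sets [HaRi]. Let $\Sigma(U)$ be the simplicial complex of rigid sets in $U$.

**Lemma 4.2.** *If $U\ne0$ is exceptional, then $\Sigma(U)$ is contractible.*

*Proof.* We first show that, for a finite interval $I\subseteq\mathcal C$ and any thick $V$, the complex of rigid subsets of $I\cap V$ is empty or contractible. Induct on $|I\cap V|$, which we may assume is at least two.

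Let $X$ be the largest element. By (4), its link is the complex on $I\cap V\cap X^\perp$, and this set contains the second largest element. The link and the deletion of $X$ are contractible by induction. This proves the claim.

The claim settles the case where $U$ has no bundles. By passing to unions, it also shows that the complex $\Sigma_{\rm bun}(V)$ of rigid sets of bundles in $V$ is empty or contractible.

Suppose $U$ contains a bundle, and let $\sigma$ be a simplex of torsion sheaves in $\Sigma(U)$. The simplices of bundles joinable to $\sigma$ form $L_\sigma=\Sigma_{\rm bun}(U\cap\sigma^\perp)$. This is nonempty, since $U=(U\cap\sigma^\perp)\langle\sigma\rangle$. We obtain $\Sigma(U)$ from $\Sigma_{\rm bun}(U)$ by attaching each $\sigma*L_\sigma$ along $\partial\sigma*L_\sigma$, in order of $\dim\sigma$. Both complexes are contractible, so the homotopy type does not change. ∎

For an exceptional sequence $E=(X_1,\dots,X_s)$, define the cycle
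$$z(E)=\sum_{\pi\in S_s}\operatorname{sgn}(\pi)\,\bigl(0<\langle X_{\pi(1)}\rangle<\langle X_{\pi(1)},X_{\pi(2)}\rangle<\dots<\langle E\rangle\bigr).$$
Up to sign, it depends only on the underlying set. The shuffle map followed by (3) defines a product with $z(E)z(E')=z(EE')$.

**Lemma 4.3.** *For $U\ne0$, the homology of $C_*([0,U])$ is concentrated in degree $s=\ell(U)$. It has as a basis the cycles $z(R)$, for rigid sets $R$ generating $U$.*

*Proof.* The case $s=1$ is clear. Otherwise, map the face poset of the $(s-2)$-skeleton of $\Sigma(U)$ to the open interval $(0,U)$ by $R\mapsto\langle R\rangle$. The preimage of $(0,V]$ is the face poset of $\Sigma(V)$. By Lemma 4.2 and Quillen's fibre lemma, the map is a homotopy equivalence.

The complex $\Sigma(U)$ is contractible of dimension at most $s-1$. So the boundaries of its $(s-1)$-simplices $R$ form a basis of the reduced homology of the skeleton. They map to $\pm z(R)$. ∎

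Given an exceptional set $E$, order its bundles first, in their directed order. Follow them by its torsion members, in a directed order of the subcategory they generate. For distinct $X,Y\in E$, we then have
$$\operatorname{Hom}(X,Y)\ne0\Rightarrow X<Y,\qquad\operatorname{Ext}^1(X,Y)\ne0\Rightarrow Y<X.\tag{5}$$
Let $\mathbb NE\subset K_0$ be the monoid generated by $E$. Let $\nu(E)$ be the number of exceptional objects with class in $\mathbb NE$.

**Lemma 4.4.** *The number $\nu(E)$ is finite. If $E$ is not rigid, then $z(E)$ is an integer combination of cycles $z(R)$, with $R$ rigid, $\langle R\rangle=\langle E\rangle$ and $\mathbb NR\subsetneq\mathbb NE$.*

*Proof.* Exceptional sheaves are determined by their classes. In an exceptional class $x\in\mathbb NE$, the coefficients of the bundles are bounded, because ranks are bounded. The quadratic form is positive definite on the span of the torsion members. So $\chi(x,x)=1$ bounds the remaining coefficients.

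Arrange $E$ into an exceptional sequence with as few inversions as possible for the order in (5). If $E$ is not rigid, this sequence has consecutive terms $X,Y$ with $X>Y$. Then $\operatorname{Hom}(X,Y)=0$. Also $\operatorname{Ext}^1(X,Y)\ne0$, since otherwise we could swap them.

Thus $X$ and $Y$ are the simples of a quiver with two vertices. Finiteness of $\nu(E)$ forces this quiver to be $A_2$. If $Z$ is the nonsplit extension, then
$$z(X,Y)=-z(Z,X)-z(Y,Z).$$
Replacing $X$ or $Y$ by $Z$ strictly shrinks $\mathbb NE$ and decreases $\nu$. Multiply the identity by the remaining factors and induct on $\nu$. ∎

*Proof of Proposition 4.1.* First take homology in the index $b$. By Lemma 4.3 and the Eilenberg–Zilber theorem, only $b=\ell(W)$ survives. The remaining complex has basis $[R_1|\cdots|R_a]$, where the $R_i$ are nonempty rigid sets with $W=\langle R_1\rangle\cdots\langle R_a\rangle$. Its differential multiplies the cycles of adjacent blocks.

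Filter by $\nu(E)$, where $E=\bigcup R_i$. By Lemma 4.4 and linear independence of $E$, merging two blocks with non-rigid union lowers the filtration. So the associated graded complex splits according to $E$, and its differential only merges blocks with rigid union.

Fix $E$, and list each block in the increasing order of (5). Concatenating the blocks gives an exceptional sequence $(X_1,\dots,X_s)$. Filter again, by its number of inversions. The new associated graded complex splits according to this sequence.

In one summand, a basis element has a bar at every descent and at any subset of the ascents. All subsets occur, because increasing runs are rigid by (5). The differential deletes bars at ascents, with signs. Hence the summand is acyclic if the sequence has an ascent.

If it has no ascent, then (5) and exceptionality show that $E$ is Hom-orthogonal. Every object of $W\cap\mathcal A$ is then filtered by $E$. So $W$ has at most $\nu(E)$ exceptional objects, contrary to hypothesis.

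Both filtrations are bounded below and exhaustive, so the proposition follows. ∎

## 5. Simple elliptic singularities

### 5.1 The unfolding

Let $n=8,9,10$ for $\widetilde E_6,\widetilde E_7,\widetilde E_8$, respectively. Following [HeR], write the universal unfolding of the Legendre normal form as
$$F_t=f_\lambda+t_1+\sum_{j=2}^{n-1}t_jm_j,\qquad t\in M=\mathbb C^{n-1}\times\mathbb H.$$
Here the $m_j$ are monomials, and $\mathbb H$ is the universal cover of the $\lambda$-line $\mathbb C\setminus\{0,1\}$.

The Lyashko–Looijenga map $LL:M\to\operatorname{Sym}^n\mathbb C$ records the critical values of $F_t$. Let $M^\circ$ be the locus where there are $n$ distinct critical values. The *discriminant complement* $M^{\rm reg}$ is the locus where $0$ is not a critical value. By quasi-homogeneity and topological triviality in $\lambda$ [Lo], it has the homotopy type of the local discriminant complement of each $f_\lambda$.

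We use three known results.

**(S1)** The map $LL$ is holomorphic and weighted homogeneous, with positive weights on $t_1,\dots,t_{n-1}$. All critical points of $F_t$ are simple (ADE) unless $t_2=\dots=t_{n-1}=0$ [Sa1].

**(S2)** The map $LL:M^\circ\to\operatorname{Conf}_n(\mathbb C)$ is a covering (Jaworski; see [HeR, Theorem 6.2]).

**(S3)** Fix a configuration and a distinguished system of paths. Taking vanishing cycles is a bijection from the fibre of $LL$ to the set of distinguished bases up to signs [HeR, Theorem 7.1].

Let $\mathbb X$ have the weights $(p_1,p_2,p_3)$ given in Theorem C. The singularity $x^{p_1}+y^{p_2}+z^{p_3}$ has a distinguished basis whose Stokes matrix is the tensor product of those of types $A_{p_i-1}$ [HeR, §2.6]. By [KLM], this is also the Euler matrix of a full exceptional sequence in $D$.

Under the resulting isomorphism of lattices, Picard–Lefschetz moves correspond to mutations. The braid group is transitive on the generating exceptional sequences of each exceptional subcategory [CB, KM]. Since exceptional sheaves are determined by their classes, *we may replace distinguished bases in (S3) by full exceptional sequences*.

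When the critical values have distinct real parts, use vertical paths toward $-i\infty$. This attaches the terms of an exceptional sequence to the critical values, from left to right. When two neighbours exchange their horizontal order, the sequence undergoes the mutation in which *the lower critical value keeps its object*.

A *disc* will mean an open subset of $\mathbb C$ diffeomorphic to $\mathbb R^2$. For a disjoint union of discs $\Omega=\Omega_1\sqcup\dots\sqcup\Omega_d$, let $M(\Omega)$ be the set of $t$ with all critical values in $\Omega$.

The components of $M(\Omega)$ can be computed in $M^\circ$, whose complement is a hypersurface. By (S2) and isotopy of embeddings, for this purpose we may replace the discs by vertical strips. Braid transitivity then identifies the components with factorizations
$$D=W_1\cdots W_d,\qquad W_i\in\mathcal E.\tag{6}$$
The factor $W_i$ is generated by the vanishing cycles along paths in $\Omega_i$, continued to the base point along a common arc. The disc $\Omega_i$ contains $\ell(W_i)$ critical values, counted with multiplicity. Call it *occupied* if $W_i\ne0$.

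### 5.2 Acyclicity of the pieces

We need a standard lemma on a construction of Segal [Se]. Let $Y$ be a simplicial set and $\Theta$ a nonempty totally ordered set with no maximum. Let $Y^\Theta$ be the $\Delta$-complex with $j$-simplices $(\theta_0<\dots<\theta_j;\,y)$, where $y\in Y_j$.

**Lemma 5.1.** *The projection from $Y^\Theta$ to the realization of $Y$ is a homotopy equivalence.*

*Proof.* The construction preserves colimits and inclusions. By induction over skeleta, it suffices to treat the standard $g$-simplex. In that case, any finite subcomplex of $Y^\Theta$ lies in a cone with apex $(\theta;g)$, for $\theta$ large. ∎

**Proposition 5.2.** *Every component $Z$ of $M(\Omega)$ with at least two occupied discs is acyclic.*

*Proof.* Use descending induction on the number of occupied discs, which is at most $n$. Let $Z$ correspond to (6).

**Case 1: all $W_i$ are finite.** This includes the initial case of the induction.

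First, the map $(LL,\operatorname{pr}_{\mathbb H})$ is proper. Indeed, suppose all critical values vanish. The Milnor lattice is then the orthogonal sum of the local Milnor lattices. It is not definite, so (S1) forces $t_1=\dots=t_{n-1}=0$. Properness follows from weighted homogeneity.

Put $B=\prod_i\operatorname{Sym}^{\ell(W_i)}\Omega_i$ and $Z^\circ=Z\cap M^\circ$. Since the $W_i$ are finite, $Z^\circ$ is a finite covering of the locus of distinct points in $B$. By the Grauert–Remmert theorem, it extends to a finite map $\overline Z\to B$ with $\overline Z$ normal and connected.

View $\mathbb H$ as the unit disc. By Riemann extension and the maximum principle, the $\mathbb H$-coordinate extends to a map $\overline Z\to\mathbb H$. The other coordinates are then locally bounded by properness, so they also extend. The resulting map $\overline Z\to Z$ is proper with dense image, hence surjective. Therefore $Z\to B$ is proper with finite fibres.

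Identify each $\Omega_i$ conformally with the unit disc. Scaling $B$ by $s\in(0,1]$ lifts to a homotopy of holomorphic maps $h_s:Z^\circ\to Z^\circ$, with $h_1$ the identity. Near any point of $Z$, all the $h_s$ take values in one compact subset of $Z$. So they extend to an equicontinuous family of holomorphic self-maps of $Z$, and the extended homotopy is continuous.

As $s\to0$, this homotopy moves any compact connected set into an arbitrarily small neighbourhood of the finite fibre over the origin. It therefore moves the set into a ball. Hence $Z$ is contractible.

**Case 2: some $W=W_i$ is not finite.** Every $t\in Z$ has at least two distinct critical values, so its critical points are simple by (S1). If it had only one critical value in $\Omega_i$, the lattice of $W$ would be definite, and $W$ would be finite. So every $t\in Z$ has at least two distinct critical values in $\Omega_i$.

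Identify $\Omega_i$ with $\mathbb R^2$ using the strip model. For a vertical or horizontal line $L\subset\mathbb R^2$, let $O_L\subset Z$ be the open set where the critical values in $\Omega_i$ miss $L$ and occur on both sides of it. These sets cover $Z$.

A finite intersection of them is a union of components of $M(\Omega')$, where $\Omega'$ is obtained by cutting $\Omega_i$ along the lines. These components have more occupied discs, so they are acyclic by induction. By the Mayer–Vietoris spectral sequence, the augmented Čech complex of components computes the reduced homology of $Z$.

Take $a-1$ vertical lines and $b-1$ horizontal lines. We claim that the components of their intersection correspond to the data
$$W=V_1\cdots V_a,\qquad 0=V_{c,0}\subseteq V_{c,1}\subseteq\dots\subseteq V_{c,b}=V_c\quad(1\le c\le a)\tag{7}$$
in $\mathcal E$, with the first and last rows and columns occupied. Here $V_{c,j}$ is generated by the objects attached to the critical values in column $c$ and in the lowest $j$ rows.

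These subcategories are constant on components, because the lower critical value keeps its object in each crossing. To see that they classify the components, use configurations that rise from left to right within each column. The braid groups of the grid cells then act on consecutive blocks of the exceptional sequence. Their orbits are given by (7), by braid transitivity. This proves the claim.

Deleting a horizontal line deletes one step of every flag. Deleting a vertical line multiplies two adjacent flags termwise, as in (3). So the data (7) form an augmented bisimplicial set, whose degeneracies double a line.

Apply Lemma 5.1 in each direction to forget the positions of the lines, and then pass to normalized chains. This leaves exactly the data with no empty row or column. The resulting double complex is $\Gamma(W)$, up to a shift of degrees. Since $W\ne D$, it is acyclic by Proposition 4.1. ∎

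### 5.3 Proof of Theorem C

Let $S$ be an open sector with apex $0$, possibly a slit plane. Translation along the bisector of $S$ preserves $S$ and eventually moves every compact set into $S$. Translating $t_1$ accordingly shows that $M(S)\to M$ is a weak equivalence. So $M(S)$ is contractible.

For $\theta\in\Theta=(\pi,2\pi)$, put
$$U_\theta=M\bigl(\mathbb C\setminus\mathbb R_{\ge0}e^{i\theta}\bigr).$$
These contractible open sets cover $M^{\rm reg}$. Every component of a finite intersection is acyclic. This follows from the preceding paragraph if one sector is occupied, and from Proposition 5.2 otherwise.

For $\theta_0<\dots<\theta_j$, the components of $U_{\theta_0}\cap\dots\cap U_{\theta_j}$ correspond to factorizations $D=W_1\cdots W_jW_{j+1}$. For $i\le j$, define $W_i$ using paths that go to infinity within the sector between $\theta_{i-1}$ and $\theta_i$, and reach the base point through the lower half-plane. Paths from the remaining sector leave to the right, and $W_{j+1}$ is determined by the other factors.

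Deleting an interior ray multiplies adjacent factors. Deleting an extreme ray drops $W_1$ or $W_j$ from $(W_1,\dots,W_j)$. Thus the $\Delta$-complex of components of intersections is $N(\mathcal E)^\Theta$. By Lemma 5.1, it is homotopy equivalent to $K(\mathcal E)$.

Pull the open cover back to the universal cover $\widetilde M$ of $M^{\rm reg}$, and let $\widetilde N$ be its complex of components. Since each $U_\theta$ is simply connected, each component upstairs maps homeomorphically to one downstairs. Hence $\pi_1M^{\rm reg}$ acts freely on $\widetilde N$, with quotient $N(\mathcal E)^\Theta$.

The components are acyclic, so $H_*(\widetilde M)\cong H_*(\widetilde N)$. They are connected, so the nerve map $\widetilde M\to\widetilde N$ is surjective on $\pi_1$. Therefore $\widetilde N$ is the universal cover of $N(\mathcal E)^\Theta$, and $\pi_1M^{\rm reg}\cong G(\mathcal E)$.

By Theorem B, $\widetilde N$ is contractible. So $\widetilde M$ is simply connected and acyclic, hence contractible. Both $M^{\rm reg}$ and $K(\mathcal E)$ are thus classifying spaces for $G(\mathcal E)$. ∎

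### 5.4 Proof of Corollary D

The elliptic Artin group is $\pi_1M^{\rm reg}$ [vdL], so the statements about groups follow from Theorems B and C.

By [Lo] (see also [Al, §8]), each slice of $M^{\rm reg}$ with $\lambda$ fixed is homotopy equivalent to $M^{\rm reg}$. It has a covering space $H\times\mathbb C^*$, where
$$H=\{x\in\mathfrak h:\alpha(x)\notin\Pi\text{ for every root }\alpha\}.$$
Here $\mathfrak h$ is the Cartan subalgebra of type $E_6$, $E_7$ or $E_8$, and $\Pi$ is the period lattice of the corresponding elliptic curve. So $H$ is aspherical. It covers the complement of the elliptic Weyl arrangement, which is therefore aspherical too. ∎

## References

- [Al] D. Allcock, *Completions, branched covers, Artin groups and singularity theory*, Duke Math. J. 162 (2013).
- [BBNS] B. Baumeister, I. Burban, G. Neaime, C. Schwabe, *Non-crossing partitions for exceptional hereditary curves*, arXiv:2512.01729.
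- [Be1] D. Bessis, *Garside categories, periodic loops and cyclic sets*, arXiv:math/0610778.
- [Be2] D. Bessis, *Finite complex reflection arrangements are $K(\pi,1)$*, Ann. of Math. 181 (2015).
- [CB] W. Crawley-Boevey, *Exceptional sequences of representations of quivers*, CMS Conf. Proc. 14 (1993).
- [DDGKM] P. Dehornoy, F. Digne, E. Godelle, D. Krammer, J. Michel, *Foundations of Garside Theory*, EMS, 2015.
- [DR] V. Dlab, C. M. Ringel, *Indecomposable representations of graphs and algebras*, Mem. Amer. Math. Soc. (1976).
- [GL] W. Geigle, H. Lenzing, *Perpendicular categories with applications to representations and sheaves*, J. Algebra 144 (1991).
- [HaRe] D. Happel, I. Reiten, *Hereditary abelian categories with tilting object over arbitrary base fields*, J. Algebra 256 (2002).
- [HaRi] D. Happel, C. M. Ringel, *Tilted algebras*, Trans. Amer. Math. Soc. 274 (1982).
- [HeR] C. Hertling, C. Roucairol, *Distinguished bases and Stokes regions for the simple and the simple elliptic singularities*, arXiv:1806.00996.
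- [HK] A. Hubery, H. Krause, *A categorification of non-crossing partitions*, J. Eur. Math. Soc. 18 (2016).
- [HR] E. J. Hanson, N. Reading, *Para-exceptional sequences for tame hereditary algebras and McCammond–Sulway lattices*, arXiv:2510.16177.
- [JN] M. Josuat-Vergès, P. Nadeau, *Koszulity of dual braid monoid algebras via cluster complexes*, Ann. Math. Blaise Pascal 30 (2023).
- [KLM] D. Kussin, H. Lenzing, H. Meltzer, *Triangle singularities, ADE-chains, and weighted projective lines*, Adv. Math. 237 (2013).
- [KM] D. Kussin, H. Meltzer, *The braid group action for exceptional curves*, Arch. Math. 79 (2002).
- [Ku] D. Kussin, *Noncommutative curves of genus zero*, Mem. Amer. Math. Soc. 201 (2009).
- [LM] H. Lenzing, H. Meltzer, *Sheaves on a weighted projective line of genus one, and representations of a tubular algebra*, CMS Conf. Proc. 14 (1993).
- [Lo] E. Looijenga, *On the semi-universal deformation of a simple-elliptic hypersurface singularity I, II*, Topology 16 (1977) and 17 (1978).
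- [McS] J. McCammond, R. Sulway, *Artin groups of Euclidean type*, Invent. Math. 210 (2017).
- [OA] OpenAI, *Harmonic heights and the Artin $K(\pi,1)$ conjecture*, preprint, 2026.
- [PS] G. Paolini, M. Salvetti, *Proof of the $K(\pi,1)$ conjecture for affine Artin groups*, Invent. Math. 224 (2021).
- [Ri] C. M. Ringel, *The braid group action on the set of exceptional sequences of a hereditary Artin algebra*, Contemp. Math. 171 (1994).
- [Ru] W. Rump, *Von Neumann algebras, L-algebras, Baer\*-monoids, and Garside groups*, Forum Math. 30 (2018).
- [Sa1] K. Saito, *Einfach-elliptische Singularitäten*, Invent. Math. 23 (1974).
- [Sa2] K. Saito, *Second homotopy classes associated with non-cancellative monoids*, arXiv:2312.16951.
- [Se] G. Segal, *Classifying spaces and spectral sequences*, Publ. Math. IHÉS 34 (1968).
- [vdL] H. van der Lek, *The homotopy type of complex hyperplane complements*, thesis, Nijmegen, 1983.
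- [YZ] J. Yan, S. Zhu, *Affine dual braid monoids: finite cores, exceptional cluster complexes, and Koszul resolutions*, arXiv:2608.17498.
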